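\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathrm g}
\newcommand{\id}{\operatorname{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\uchi}{\underline{\chi}}
\newcommand{\usig}{\underline{\sigma}}
\newcommand{\cW}{\mathcal W}
\newcommand{\cC}{\mathcal C}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{\sc Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Geography and smooth classification of pinched four-manifolds}
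\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every $0<\delta\leq1$, we find the best pointwise inequality between the signature and Euler integrands of a $\delta$-pinched $4$-manifold. It implies $27\delta\,\sigma^2\leq(1-\delta)\chi^2$ for either sign of the curvature. We also show that a closed $4$-manifold with pointwise $\frac17$-pinched positive curvature is diffeomorphic to $S^4$, $\R P^4$, or $\C P^2$.
\end{abstract}
\maketitle

\section{Introduction}

Bounds on the sectional curvature of a $4$-manifold constrain its \emph{geography}, that is, the pair formed by its signature $\sigma$ and Euler characteristic $\chi$. Given $0<\delta\leq1$, call $(M,\g)$ \emph{pointwise $\delta$-pinched} if there is a positive function $\kappa$ such that $\delta\kappa\leq\sec\leq\kappa$ everywhere, or $-\kappa\leq\sec\leq-\delta\kappa$ everywhere. If $\kappa\equiv1$, we drop the word ``pointwise''. All manifolds are connected and complete.

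Extending work of Ville~\cite{V1,V2}, Bettiol, Kummer, and Mendes~\cite[Thm.~A]{BKM} proved that $\delta$-pinched $4$-manifolds satisfy $|\sigma|\leq\lambda_{\rm BKM}(\delta)\,\chi$, for an explicit function $\lambda_{\rm BKM}$. They did so by comparing the curvature integrands of $\sigma$ and $\chi$. Our first result determines the best constant in this comparison for all $\delta$.

\begin{mainthm}\label{thm:A}
Let $(M^4,\g)$ be oriented, and either closed and pointwise $\delta$-pinched, or $\delta$-pinched with finite volume. Then
\[
|\sigma(M)|\leq\lambda(\delta)\,\chi(M)\leq\sqrt{\frac{1-\delta}{27\,\delta}}\;\chi(M),
\]
where $\lambda$ is given by \eqref{eq:lambda}. For every $\delta\in(0,1]$, the number $\lambda(\delta)$ is the maximum of the ratio of the signature integrand to the Euler integrand over all $\delta$-pinched curvature operators. Moreover, $\lambda(\delta)\sqrt{27\delta}\to1$ as $\delta\searrow0$, and
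\begin{equation}\label{eq:closed}
\lambda(\delta)=\frac{8(1-\delta)^2}{24\delta^2-12\delta+15}\qquad\text{for }\ \tfrac19\leq\delta\leq1.
\end{equation}
\end{mainthm}

For noncompact $M$, the symbol $\sigma(M)$ stands for the $L^2$-signature. The function $\lambda_{\rm BKM}$ agrees with \eqref{eq:closed} for $\delta\geq\delta_3\cong0.211$, and is strictly larger than $\lambda$ for all $\delta<\delta_3$, see Remark~\ref{rem:compare}. For example, $\lambda(\frac19)\cong0.453$, whereas $\lambda_{\rm BKM}(\frac19)\cong0.632$.

\subsection{Positively pinched 4-manifolds}
Closed $4$-manifolds with pointwise $\frac14$-pinched positive curvature are classified up to diffeomorphism by Chen~\cite{Chen}; see Brendle and Schoen~\cite{BS} for all dimensions. Petersen and Tao~\cite{PT} lowered the global pinching constant to $\frac14-\varepsilon$, for an unspecified $\varepsilon>0$. Using a theorem of Di\'ogenes and Ribeiro~\cite{DR}, it was shown in \cite[Thm.~B]{BKM} that simply-connected $4$-manifolds with $\frac1{1+3\sqrt3}\leq\sec\leq1$ are \emph{homeomorphic} to $S^4$ or $\C P^2$. We lower this constant from about $0.161$ to $\frac17\cong0.143$, ask only for pointwise pinching, and identify the \emph{smooth} structure.

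\begin{mainthm}\label{thm:B}
A closed $4$-manifold with pointwise $\frac17$-pinched positive sectional curvature is diffeomorphic to $S^4$, $\R P^4$, or $\C P^2$.
\end{mainthm}

In particular, for $\frac17\leq\delta\leq\frac14$, the largest value of $|\sigma|/\chi$ among positively $\delta$-pinched $4$-manifolds is exactly $\frac13$. Some pinching is needed in Theorem~\ref{thm:B}, since Brendle and Hung~\cite{BH} constructed a metric with $\sec>0$ on $S^2\times S^2$. The constant $\frac17$ is the limit of our pointwise estimate (Remark~\ref{rem:seven}), but we do not know the optimal constant for the classification.

\subsection{Negatively pinched 4-manifolds}
At $\delta=\frac14$, both bounds in Theorem~\ref{thm:A} become Ville's inequality $|\sigma|\leq\frac13\chi$, which is an equality for compact quotients of $\C H^2$. They also give $|\sigma|<\frac12\chi$ for $\delta\geq\frac19$, and $|\sigma|\leq\chi$ for $\delta\geq\frac1{28}\cong0.036$; the function $\lambda_{\rm BKM}$ yields the latter for $\delta\gtrsim0.052$. The optimality in Theorem~\ref{thm:A} concerns the integrands. We do not claim that $\lambda(\delta)$ is approached by manifolds when $\delta\neq\frac14,1$.

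\subsection{Methods of proof}
As in \cite{BKM}, we start from the Finsler--Thorpe Trick. The traceless Ricci estimate of \cite[\S5]{BKM} uses one curvature bound at a time. We use both together, which reduces the optimization behind Theorem~\ref{thm:A}, without loss, to a three-parameter family of curvature operators.

For Theorem~\ref{thm:B}, a second two-sided estimate shows that $\frac17$-pinching forces $\int|W|^2\leq\frac{16}3\pi^2\chi$. We then apply a conformal criterion (Theorem~\ref{thm:conf}) that extends the sphere theorem of Chang, Gursky, and Yang~\cite{CGY2}, whose hypothesis is $\int|W|^2<4\pi^2\chi$. For oriented manifolds and with strict inequality, this criterion was conjectured by Chang, Gursky, and Zhang~\cite[Conj.~1.2]{CGZ}; partial results appear there and in Lai~\cite{Lai}. As we have no published proof to quote, we give one in the appendices. It follows Bour's strategy~\cite{Bour} of combining a fourth-order gradient flow with a gap theorem. The gap theorem is a Bach-flat version of one of Gursky~\cite{G3}. The idea of controlling a second-order equation for $W_+$ through a conformal gauge involving $Q$-curvature comes from Gover and Gursky~\cite{GG}.

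\subsection{Explicit function $\lambda(\delta)$}
Throughout, set $k=\frac1\delta-1$ and
\[
\mathcal D_k=\big\{(a,b,y)\in\R^3: a\geq0,\ 0\leq y\leq b,\ \sqrt a+\sqrt b\leq\sqrt{2k}\,\big\}.
\]
The function in Theorem~\ref{thm:A} is
\begin{equation}\label{eq:lambda}
\lambda(\delta)=\frac83\,\max_{\mathcal D_k}\,\frac{a^2-y^2}{(6-a+3b-2y)^2+24a+4(a-y)^2}.
\end{equation}

\section{Preliminaries on 4-manifolds}

\subsection{Curvature operators}
We follow the conventions of \cite[\S2]{BKM}. With respect to $\wedge^2=\wedge^2_+\oplus\wedge^2_-$, a curvature operator has the form
\[
R=\begin{pmatrix}u\id+W_+&C^{\rm t}\\ C&u\id+W_-\end{pmatrix},\qquad u=\tfrac1{12}\operatorname{scal}.
\]
Norms are Hilbert--Schmidt, and $|W|^2=|W_+|^2+|W_-|^2$. The \emph{Finsler--Thorpe Trick} states that $\sec_R\geq0$ if and only if $R+t\,*\succeq0$ for some $t\in\R$. On closed manifolds, and on those in Theorem~\ref{thm:A}, one has $\pi^2\chi=\int\uchi(R)$ and, if they are oriented, $\pi^2\sigma=\int\usig(R)$, where
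\begin{equation}\label{eq:integrands}
8\uchi(R)=6u^2+|W|^2-2|C|^2,\qquad 12\usig(R)=|W_+|^2-|W_-|^2,
\end{equation}
see \cite[\S2.6]{BKM}. Recall also Milnor's observation that $\uchi(R)>0$ if $\sec_R>0$.

\subsection{Conformal invariants}
Let $M^4$ be closed, and let $Y$ be the Yamabe constant of $[\g]$, so that $Y\leq8\sqrt6\,\pi$. We normalize the $Q$-curvature as $Q=-\Delta u+3u^2-|C|^2$, where $\Delta=\tr\nabla^2$. Then
\begin{equation}\label{eq:Q}
\int Q=4\pi^2\chi-\tfrac12\int|W|^2=2\pi^2(2\chi+3\sigma)-\int|W_+|^2,\qquad Y^2\geq48\int Q.
\end{equation}
The second equality requires an orientation, and the inequality follows by evaluating at a Yamabe metric. If $Y>0$ and $\int Q>0$, the following hold.
\begin{enumerate}[\rm (F1)]
\item The class $[\g]$ contains a metric with $\Ric>0$, and a metric with $u>0$ and $Q>0$. See \cite{CGY1}; for the latter, take the parameter in \cite[\S4]{CGY1} to be $\frac23$.
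\item The kernel of the Paneitz operator consists of the constants \cite{G2}.
\item If $M$ is oriented and $\int|W_+|^2<2\int Q$, then $b_+(M)=0$ \cite{G1}.
\end{enumerate}

\section{Pinched curvature operators}

The forms \eqref{eq:integrands} are homogeneous of degree $2$. Up to sign and scaling, it therefore suffices to study the set $\Omega_k$ of curvature operators with $1\leq\sec_R\leq1+k$. Given $R\in\Omega_k$, choose $t$ such that
\begin{equation}\label{eq:P}
P=R-\id+t\,*=\begin{pmatrix}A&C^{\rm t}\\ C&B\end{pmatrix}\succeq0.
\end{equation}
Then $0\leq\sec_P\leq k$, $\tr A+\tr B=6(u-1)$, and $W_+$, $W_-$ are the traceless parts of $A$, $B$. Taking Schur complements, we may write
\begin{equation}\label{eq:S}
C=SA^{1/2},\qquad SS^{\rm t}\preceq B.
\end{equation}
For $\vec v\in\R^3$, let $\vec v^{\,\circ}$ be its component orthogonal to $(1,1,1)$.

\begin{lemma}\label{lem:diag}
For each $R\in\Omega_k$, there are $0\leq a_1\leq a_2\leq a_3$, $b_1,b_2,b_3\geq0$, and $\beta\in[0,b_3]$ such that $\sqrt{a_3}+\sqrt\beta\leq\sqrt{2k}$, $6u=6+\sum(a_i+b_i)$, and
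\[
|W_+|=|\vec a^{\,\circ}|,\qquad|W_-|\geq|\vec b^{\,\circ}|,\qquad|C|^2\leq a_1b_1+a_2b_2+a_3\beta.
\]
\end{lemma}

\begin{proof}
Let $H_i$ be an orthonormal eigenbasis of $A$, with eigenvalues $a_i$, and put $\beta_i=|SH_i|^2$, so that $|C|^2=\sum a_i\beta_i$. By polar decomposition, there is an isometry $O\colon\wedge^2_+\to\wedge^2_-$ with $SS^{\rm t}=O\,S^{\rm t}S\,O^{\rm t}$. Hence the diagonal entries $b_i=\langle BOH_i,OH_i\rangle$ of $B$ satisfy $b_i\geq\beta_i$, and clearly $|W_-|\geq|\vec b^{\,\circ}|$. Let $\beta=\beta_3$, and choose a unit $K\in\wedge^2_-$ with $SH_3=\sqrt\beta\,K$. Then $\langle BK,K\rangle\geq|S^{\rm t}K|^2\geq\beta$. Evaluating $\sec_P$ on the plane $(H_3+K)/\sqrt2$ gives $2k\geq a_3+2\sqrt{a_3\beta}+\beta$.
\end{proof}

We now describe the family that contains the extremal operators. For $(a,b,y)\in\mathcal D_k$, define $R_{a,b,y}$ by \eqref{eq:P}, with
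\[
A=\diag(0,0,a),\qquad B=\diag(b-y,b-y,b),\qquad C=\diag(0,0,\sqrt{ab}),
\]
and $t=\frac16(\tr A-\tr B)$, which ensures the Bianchi identity. Here $P\succeq0$ and $2\sec_P\leq a+2\sqrt{ab}+b\leq2k$, so $R_{a,b,y}\in\Omega_k$. By \eqref{eq:integrands},
\begin{equation}\label{eq:model}
\begin{aligned}
18\,\usig(R_{a,b,y})&=a^2-y^2,\\
48\,\uchi(R_{a,b,y})&=(6+a+3b-2y)^2+4a^2+4y^2-12ab\\
&=(6-a+3b-2y)^2+24a+4(a-y)^2.
\end{aligned}
\end{equation}
Thus \eqref{eq:lambda} is the maximum of $\usig/\uchi$ on this family.

\section{Lower bounds}

The case $\delta=1$ is trivial, so assume $k>0$. Set $\eta=\frac2{3\lambda(\delta)}$ and
\[
I(R)=48\big(\uchi(R)-\tfrac1{\lambda(\delta)}\usig(R)\big)=36u^2+6(1-\eta)|W_+|^2+6(1+\eta)|W_-|^2-12|C|^2.
\]
By the definition of $\lambda$, we have $I(R_{a,b,y})\geq0$ on $\mathcal D_k$, with equality somewhere.

\begin{theorem}\label{thm:pointwise}
$I(R)\geq0$ for all $R\in\Omega_k$.
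\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:diag} and put $L=6+\sum b_i-\sum a_i$. Using the identity $\sum a_ib_i=\frac13(\sum a_i)(\sum b_i)+\langle\vec a^{\,\circ},\vec b^{\,\circ}\rangle$ and completing squares, we obtain
\[
I(R)\geq L^2+24\sum a_i+6(1+\eta)\Big|\vec b^{\,\circ}-\frac{\vec a^{\,\circ}}{1+\eta}\Big|^2-\frac{6\eta^2}{1+\eta}|\vec a^{\,\circ}|^2+12a_3(b_3-\beta).
\]
Write $a=a_3$, $b=b_3$, $p=\frac12(a_1+a_2)$, and $q=\frac12(b_1+b_2)$. Since $a_1,a_2\in[0,a]$, we have $|\vec a^{\,\circ}|^2\leq\frac23a^2$. Also, $|\vec v^{\,\circ}|^2\geq\frac23(v_3-\frac{v_1+v_2}2)^2$ for every $\vec v$. Therefore
\[
I(R)\geq\Phi:=L^2+24(a+2p)+4(1+\eta)\gamma^2-\frac{4\eta^2a^2}{1+\eta}+12a(b-\beta),
\]
where $L=6+b+2q-a-2p$ and $\gamma=b-q-\frac{a-p}{1+\eta}$.

Fix $a$, and minimize $\Phi$ over all $p,q\geq0$ and $0\leq\beta\leq b$ with $\sqrt a+\sqrt\beta\leq\sqrt{2k}$. The function $\Phi$ is proper and bounded below on this closed set, so a minimum point exists. It suffices to show that $\Phi\geq0$ there. Note that
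\[
\partial_p\Phi=48-4L+8\gamma,\qquad\partial_q\Phi=4L-8(1+\eta)\gamma.
\]

\emph{Case $p>0$.} Then $L=12+2\gamma$. Suppose also $q>0$, so that $\gamma=6/\eta>0$ and $L>12$. We must have $b>0$, since otherwise $\gamma>0$ gives $p>q$ and $L<6$. Decreasing $b$ slightly, and $\beta$ by the same amount if $\beta>0$, now lowers $\Phi$, which is impossible. Hence $q=0$, and
\[
12+\gamma=L-\gamma\leq6-\frac{\eta a}{1+\eta}.
\]
It follows that $(1+\eta)\gamma^2\geq\frac{\eta^2a^2}{1+\eta}$, so $\Phi\geq0$.

\emph{Case $p=0$.} Expanding, we find
\[
\Phi=(6+a+b+2q)^2+4(1-\eta)a^2+4(1+\eta)(b-q)^2-12a\beta.
\]
As $\partial_q\Phi>0$ when $q>b$, we have $q\leq b$. Then $\partial_b\Phi>0$, so $b=\beta$. Thus $(a,b,b-q)\in\mathcal D_k$, and $\Phi=I(R_{a,b,b-q})\geq0$ by \eqref{eq:model}.
\end{proof}

\begin{proposition}\label{prop:lambda}
One has $\lambda(\delta)\leq\sqrt{k/27}$ for all $k$, and $\lambda(\delta)\geq\sqrt{k/27}-\frac13$ for $k\geq12$. If $k\leq8$, then \eqref{eq:closed} holds.
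\end{proposition}

\begin{proof}
Only points with $y<a$ matter in \eqref{eq:lambda}. At such points,
\[
a+y\leq\sqrt a\,(\sqrt a+\sqrt b)\leq\sqrt{2ka},\qquad24a+4(a-y)^2\geq8(a-y)\sqrt{6a},
\]
which gives the upper bound. For the lower bound, put $d=\sqrt{3k}\geq6$ and evaluate at $a=\frac k2$, $b=a-\frac23d-2$, $y=a-d$.

Now let $k\leq8$, and let $(a,b,y)$ realize \eqref{eq:lambda}. This point minimizes
\[
I(R_{a,b,y})=L^2+24a+4(a-y)^2-4\eta(a^2-y^2),\qquad L=6-a+3b-2y.
\]
Suppose $y<b$. Then $\partial_bI\leq0$, so $L\leq0$ and $a>6+y$. Also $\partial_yI\geq0$, so $2(1+\eta)y\geq L+2a>12+2y$, that is, $y>6/\eta$. Since $a>6$, we have $(6,0,0)\in\mathcal D_k$, whence $\lambda\geq\frac13$ and $\eta\leq2$. Thus $b>3$, $a>9$, and $2k>(3+\sqrt3)^2>16$, a contradiction.

So $y=b$, and the denominator in \eqref{eq:lambda} is $36+12(a+b)+5(a-b)^2$. The quotient increases when $(a,b)$ is scaled up, so $a=\frac k2(1+z)^2$ and $b=\frac k2(1-z)^2$ for some $z\in[0,1]$. Hence
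\[
\lambda(\delta)=\frac{4k^2}{9(k+3)}\,\max_{0\leq z\leq1}\frac{z(1+z^2)}{1+\rho z^2},\qquad\rho=\frac{k(5k+3)}{3(k+3)}\leq\frac{344}{33}<5+4\sqrt2.
\]
The maximum occurs at $z=1$, because
\[
2(1+\rho z^2)-(1+\rho)z(1+z^2)=(1-z)\big(2+(1-\rho)z+(1+\rho)z^2\big)
\]
and the last factor has discriminant $\rho^2-10\rho-7<0$. Setting $z=1$ gives \eqref{eq:closed}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Theorem~\ref{thm:pointwise}, applied with both orientations, every $\delta$-pinched operator satisfies $|\usig|\leq\lambda(\delta)\uchi$, and some $R_{a,b,y}$ attains equality. Integrate, and use Proposition~\ref{prop:lambda}.
\end{proof}

\begin{remark}\label{rem:compare}
On $(0,\delta_3)$, the function $\lambda_{\rm BKM}$ has three branches, see \cite[\S1.4]{BKM}. The first, used for $\delta<0.07$, is at least $\frac1{18}(\sqrt{24/\delta}-4)>(27\delta)^{-1/2}$. The second equals $\sqrt{k/27}$ times $\big(\frac{16(1-\delta)}{5(2+\delta)}\big)^{1/2}>1$. The third exceeds \eqref{eq:closed} where $140\delta^4+40\delta^3-6\delta^2+88\delta-19<0$, that is, for $\delta<\delta_3$.
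\end{remark}

\section{Upper bounds}

\subsection{Weyl tensor}
The next estimate is the source of the constant $\frac17$.

\begin{proposition}\label{prop:weyl}
Every $R\in\Omega_k$ satisfies
\[
|W|^2+4|C|^2\leq8k(u-1)\leq2ku^2.
\]
In particular, $|W|^2\leq\frac{16}3\uchi(R)$ if $R$ is $\frac17$-pinched.
\end{proposition}

\begin{proof}
The Finsler--Thorpe Trick for the upper bound gives $P\preceq D=\diag(p\id,q\id)$, with $p+q=2k$. By approximation, we may assume $p,q>0$. From $0\preceq P\preceq D$ we get $PD^{-1}P\preceq P$. Taking the trace on $\wedge^2_+$ yields $|A|^2/p+|C|^2/q\leq\tr A$. By the Cauchy--Schwarz inequality, and by symmetry,
\[
(|A|+|C|)^2\leq2k\tr A,\qquad(|B|+|C|)^2\leq2k\tr B.
\]
By \eqref{eq:S}, $|C|^2=\tr(AS^{\rm t}S)\leq|A||B|$, so $2|C|\leq|A|+|B|$. Finally, $\tr A\geq|A|$ implies $|W_+|^2\leq\frac23|A|^2$, and likewise for $W_-$. Altogether,
\begin{align*}
|W|^2+4|C|^2&\leq\tfrac23\big(|A|^2+|B|^2+6|C|^2\big)\\
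&\leq\tfrac23\big((|A|+|C|)^2+(|B|+|C|)^2\big)\leq8k(u-1)\leq2ku^2.
\end{align*}
For $k=6$, this says that $16\uchi(R)-3|W|^2=12u^2-|W|^2-4|C|^2\geq0$.
\end{proof}

\begin{remark}\label{rem:seven}
The operator $R_{k/2,k/2,k/2}$ has $16\uchi-3|W|^2=(6-k)(2+k)$, so the last assertion of Proposition~\ref{prop:weyl} fails for every $\delta<\frac17$.
\end{remark}

\subsection{Diffeomorphism type}
The following tool is proved in Appendix~\ref{app:min}.

\begin{theorem}\label{thm:conf}
Let $(M^4,\g)$ be closed, with $Y>0$, $\chi(M)>0$, and $\int|W|^2\leq\frac{16}3\pi^2\chi(M)$. Then either $M$ is diffeomorphic to $S^4$, $\R P^4$, or $\C P^2$, or its universal cover is conformal to the product of two unit $2$-spheres.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Since $\sec>0$, we have $Y>0$ and $\chi(M)>0$. By Proposition~\ref{prop:weyl}, Theorem~\ref{thm:conf} applies. Suppose the universal cover were $(S^2\times S^2,e^{2\phi}\g_0)$, with $\g_0$ the product metric. At a minimum of $\phi$, a plane spanned by $\g_0$-unit vectors $e,e'$ tangent to different factors would have curvature $-e^{-2\phi}\big(\nabla^2\phi(e,e)+\nabla^2\phi(e',e')\big)\leq0$, which is impossible.
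\end{proof}

\appendix

\section{Bach-flat metrics}

\begin{proposition}\label{prop:gap}
Let $(M^4,\g)$ be closed, oriented, and Bach-flat, with $Y>0$ and $\int|W_+|^2\leq2\int Q$. Then either $W_+\equiv0$, or equality holds and $\g$ is conformal to an Einstein metric with $\nabla W_+=0$.
\end{proposition}

In this appendix only, we write $W$ for $W_+$, and assume $W\not\equiv0$. Thus $\int Q>0$.

\subsection{Conformal gauge}
By (F1), choose $\g_0\in[\g]$ with $u>0$ and $Q>0$. The density $Q\vol$ of $e^{2\phi}\g_0$ equals $(Q_{\g_0}+\frac12\mathcal P\phi)\vol_{\g_0}$, where $\mathcal P$ is the Paneitz operator. By (F2), we can choose $\phi$ so that it equals $\frac12|W|^2\vol+\varepsilon\vol_{\g_0}$, where $\varepsilon\geq0$ is determined by the total integral. All the metrics $e^{2s\phi}\g_0$, $0\leq s\leq1$, have $Q\geq0$, hence $-\Delta u+3u^2\geq0$. By the strong maximum principle and $Y>0$, the condition $u>0$ persists up to $s=1$. We may thus assume
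\begin{equation}\label{eq:gauge}
u>0,\qquad-\Delta u=|C|^2+\tfrac12|W|^2-3u^2+f,\qquad f\geq0,
\end{equation}
where $f\equiv0$ exactly when $\int|W|^2=2\int Q$.

\subsection{Differential identities}
Identify $2$-forms with skew endomorphisms of $TM$. For an endomorphism field $T$, let $\dv T=\sum(\nabla_{e_m}T)e_m$, and let $T^\pm$ be the components of its skew part in $\wedge^2_\pm$. Let $I_1,I_2,I_3$ be a local frame of $\wedge^2_+$ with $I_i^2=-\id$ and $I_1I_2=I_3$. A family indexed by $i$ is a $\wedge^2_+$-valued tensor and is differentiated as such, so the $I_i$ may be treated as parallel. Repeated indices are summed. Put $E=\Ric-3u\id$ and
\[
W_i=W_{ij}I_j,\qquad C_i=\tfrac12(EI_i+I_iE),\qquad F_i=R(I_i)=uI_i+W_i+C_i.
\]
For unit $e$, one has $\sum|W_ie|^2=|W|^2$ and $\sum|C_ie|^2=|C|^2=\frac14|E|^2$. Define
\[
\tau_i=\dv W_i,\qquad X_i=\nabla\tau_i,\qquad K_i=\tfrac12W_iE,
\]
so that $|K|^2=|C|^2|W|^2$. From $I_iW_i=0$ and the Bianchi identity $\dv(*F_i)=0$,
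\begin{equation}\label{eq:bianchi}
I_i\tau_i=0,\qquad\dv C_i=\tau_i+I_i\nabla u,\qquad\dv E=3\nabla u.
\end{equation}

The Bach equation may be written with the self-dual Weyl tensor alone, as $\nabla^c\nabla^dW_{acbd}+\frac12E^{cd}W_{acbd}=0$, cf.~\cite[\S4.H]{Besse}. This reads $I_i(X_i+K_i)^{\rm t}=0$. Subtracting it from $I_i(X_i+K_i)=0$ and taking traceless symmetric parts shows that $(X_i+K_i)^-=0$. That is,
\begin{equation}\label{eq:bach}
X_i^-=-\tfrac12(K_i-K_i^{\rm t})=-\tfrac12W_{ij}C_j.
\end{equation}

\begin{lemma}\label{lem:bochner}
$\langle\dv(X_i+2K_i),\tau_i\rangle\geq(5u-\sqrt6\,|W|)|\tau|^2+\langle W_i\nabla u,\tau_i\rangle$.
\end{lemma}

\begin{proof}
The curvature of $\wedge^2_+$ is $(R_{e,e'}\phi)_i=\epsilon_{ilj}\langle F_le',e\rangle\phi_j$. Hence $\tr X_i$ is a multiple of $\epsilon_{ilj}\langle F_l,W_j\rangle=0$, and the Ricci identity gives
\[
\dv X_i^{\rm t}=\Ric\tau_i-\epsilon_{ilj}F_l\tau_j,\qquad2\dv(X_i^+-X_i^-)=-\epsilon_{ilj}(*F_l)\tau_j.
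\]
By \eqref{eq:bach}, $X_i+2K_i=X_i^{\rm t}+2(X_i^+-X_i^-)-EW_i$. By \eqref{eq:bianchi}, $\dv(EI_j)=2\tau_j-I_j\nabla u$, so $\dv(EW_i)=E\tau_i+2W_{ij}\tau_j-W_i\nabla u$. Therefore
\[
\dv(X_i+2K_i)=3u\tau_i-2W_{ij}\tau_j+W_i\nabla u-2\epsilon_{ilj}(uI_l+W_l)\tau_j.
\]
Let $W=\diag(w_1,w_2,w_3)$ at the given point. The vectors $\nu_1=I_1\tau_1$, $\nu_2=I_2\tau_2$, $\nu_3=I_3\tau_3$ have sum zero. Paired with $\tau_i$, the last term thus contributes
\[
-2\sum_{i,j,l\text{ distinct}}(u+w_l)\langle\nu_i,\nu_j\rangle=2u|\tau|^2-4\sum_lw_l|\nu_l|^2.
\]
The total is $5u|\tau|^2-6\sum w_l|\nu_l|^2+\langle W_i\nabla u,\tau_i\rangle$. To conclude, note that the quadratic form $\diag(w_l)$ has eigenvalues $\pm|W|/\sqrt6$ on the plane $(1,1,1)^\perp$.
\end{proof}

\subsection{Three integral inequalities}
Set
\[
x=\frac{|W|}{\sqrt6\,u},\quad c=\frac{|C|}u,\quad G=\nabla|W|,\quad H=\frac{|W|}u\nabla u,\quad D=G-H=\sqrt6\,u\nabla x,
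\]
and $J=\int|C|^2|W|^2/u$. Define the vector $v$ by $|W|\langle v,e\rangle=\langle\tau_i,W_ie\rangle$, so $|v|\leq|\tau|$. The function $|W|$ is Lipschitz. Almost everywhere on $\{W=0\}$ we have $\nabla W=0$, and there we put $v=0$.

\begin{lemma}\label{lem:three}
In the gauge \eqref{eq:gauge},
\begin{align}
-J&\geq\int\tfrac25(|\tau|^2-|v|^2)+\tfrac23|G-v|^2+|D|^2-|\tau|^2+\big(3u(1-x)^2+\tfrac fu\big)|W|^2,\label{eq:one}\\
\tfrac23J&\geq\int x|\tau|^2-\tfrac1{\sqrt6}\,c\,|\tau||D|,\label{eq:two}\\
J&\geq\int\tfrac12(9-14x+3x^2+c^2)|\tau|^2+\langle v,(2-x)G-2D\rangle-u(1-x)^2|W|^2.\label{eq:three}
\end{align}
\end{lemma}

\begin{proof}
The linear map $\Psi\colon\nabla W\mapsto\tau$ has $\tr\Psi^*\Psi=20$, and its target $\{I_i\tau_i=0\}$ is an irreducible $8$-dimensional $\mathsf{SO}(4)$-module. So $\Psi\Psi^*=\frac52\id$, and $N=\nabla W-\frac25\Psi^*\tau\in\ker\Psi$ satisfies $|N|^2=|\nabla W|^2-\frac25|\tau|^2$. For unit $e$, the projection of $e\otimes W/|W|$ to $\ker\Psi$ has squared norm $\frac35$, and its inner product with $N$ is $\langle G-\frac25v,e\rangle$. Thus $|N|^2\geq\frac53|G-\frac25v|^2$, that is,
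\[
|\nabla W|^2\geq|G|^2+\tfrac25(|\tau|^2-|v|^2)+\tfrac23|G-v|^2.
\]
The Weitzenb\"ock formula for $W$, cf.~\cite[\S3]{CGY2}, is
\begin{equation}\label{eq:weitz}
\int|\tau|^2=\int|\nabla W|^2+6u|W|^2-18\det W\geq\int|\nabla W|^2+6u(1-x)|W|^2.
\end{equation}
Multiplying \eqref{eq:gauge} by $|W|^2/u$ and integrating gives
\[
\int|G|^2-|D|^2=J+\int\big(3u(x^2-1)+\tfrac fu\big)|W|^2.
\]
These three relations imply \eqref{eq:one}.

Next, pair \eqref{eq:bach} with $xC_i$ and integrate by parts, using \eqref{eq:bianchi}:
\[
\int x|\tau|^2+\langle\tau_i,C_i\nabla x\rangle=\int2x\tr(WC^{\rm t}C).
\]
The eigenvalues of $W$ are at most $2ux$, so the right side is at most $\frac23J$. This proves \eqref{eq:two}.

Finally, let $V_i$ be the endomorphism $e\mapsto\frac1u\langle\nabla u,e\rangle\tau_i$, so that $\nabla(\tau/u)=(X-V)/u$. Divide the inequality in Lemma~\ref{lem:bochner} by $u$, multiply \eqref{eq:gauge} by $|\tau|^2/2u^2$, and integrate both:
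\begin{align*}
-\int\tfrac1u\langle X+2K,X-V\rangle&\geq\int(5-6x)|\tau|^2+\langle v,H\rangle,\\
\int\tfrac1u\langle V,X-V\rangle&\geq\int\tfrac12(c^2+3x^2-3)|\tau|^2.
\end{align*}
The left sides add up to $J-\int|Z|^2/u$, where $Z=X-V+K$. Expanding $\sum|Z_i+\frac12u(1-x)W_i|^2\geq0$, and using $\sum|W_i|^2=4|W|^2$, we get
\[
|Z|^2/u\geq-(1-x)\langle Z_i,W_i\rangle-u(1-x)^2|W|^2.
\]
Since $\langle K_i,W_i\rangle=\frac12|W|^2\tr E=0$, one more integration by parts gives
\[
-\int(1-x)\langle Z_i,W_i\rangle=\int(1-x)\big(|\tau|^2+\langle v,H\rangle\big)-x\langle v,D\rangle.
\]
Substituting $H=G-D$ yields \eqref{eq:three}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
Add \eqref{eq:one}, \eqref{eq:two}, and \eqref{eq:three} with weights $5$, $6$, and $1$, so that $J$ cancels. Then use
\begin{gather*}
\tfrac12c^2|\tau|^2-\sqrt6\,c|\tau||D|+3|D|^2\geq0,\qquad2|D|^2-2\langle v,D\rangle\geq-\tfrac12|v|^2,\\
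\tfrac{10}3|G-v|^2+(2-x)\langle v,G-v\rangle\geq-\tfrac3{40}(2-x)^2|v|^2.
\end{gather*}
The result is
\[
0\geq\int\frac{3-2x+3x^2}2\,(|\tau|^2-|v|^2)+\frac{28-68x+57x^2}{40}\,|v|^2+14u(1-x)^2|W|^2.
\]
Both quadratic polynomials have negative discriminant. Hence $\tau\equiv0$, and the continuous function $x$ takes only the values $0$ and $1$, so $x\equiv1$. Now \eqref{eq:one} gives $C\equiv0$ and $f\equiv0$, and \eqref{eq:weitz} gives $\nabla W=0$.
\end{proof}

\section{Minimizing the Weyl energy}\label{app:min}

Here we prove Theorem~\ref{thm:conf}. Write $\cW$, $\cW_+$, and $\cC$ for $\pi^{-2}$ times the integrals of $|W|^2$, $|W_+|^2$, and $|C|^2$. By \eqref{eq:Q} and (F1), the universal cover $\widetilde M$ is closed. Orient it so that $\sigma(\widetilde M)\leq0$. Then, on $\widetilde M$,
\begin{equation}\label{eq:chain}
\int|W_+|^2\leq\tfrac12\int|W|^2\leq\tfrac83\pi^2\chi\leq2\int Q.
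\end{equation}
Until Section~\ref{sec:equality}, we assume the strict inequality $\cW(\g)<\frac{16}3\chi(M)$.

\subsection{Topology}
We argue as in \cite[\S2]{CGZ}. By (F3), $b_+(\widetilde M)=0$. The signature formula gives $12b_-<\frac{16}3(2+b_-)$, so $b_-(\widetilde M)\leq1$. Since $\chi(\widetilde M)=|\pi_1(M)|\chi(M)$, and $\chi(M)\geq2$ if $M$ is orientable, $M$ has one of three types:
\begin{itemize}
\item[(S)] $M$ is a homotopy sphere;
\item[(C)] $M$ is simply-connected, with $b_+=0$ and $b_-=1$;
\item[(R)] $M$ is non-orientable and doubly covered by a homotopy sphere.
\end{itemize}

\subsection{Almost minimizers}
We use the following result of Bour~\cite[Thm.~1.11]{Bour}. Let $\alpha>0$, and start the gradient flow of $\cW+\alpha\cC$ at a metric with $Y>0$ and $\cW+\alpha\cC\leq8\chi(M)$. Then either the flow subconverges smoothly, up to diffeomorphisms, to a critical metric, or a sequence of rescaled time slices converges smoothly in the pointed sense to a \emph{bubble}. By a bubble we mean a complete, noncompact, nonflat, scalar-flat, Bach-flat manifold.

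Let $\cW_0$ be the infimum of $\cW$ over metrics on $M$ with $Y>0$, and fix $\cW_1\in(\cW_0,\frac{16}3\chi(M))$. Let $\mathcal G$ be the set of metrics with $Y>0$, $\cW\leq\cW_1$, and $\cC\leq7$. By \eqref{eq:Q}, on $\mathcal G$ the curvature is bounded in $L^2$, and $Y$ is bounded away from zero.

For small $\alpha$, start the flow at a Yamabe metric with $Y>0$ and $\cW\leq\cW_0+\alpha^2$. Initially,
\[
\cC=\frac{Y^2}{48\pi^2}-4\chi+\frac12\cW<8-\frac43\chi\leq\frac{20}3.
\]
So $\cW+\alpha\cC\leq\cW_0+7\alpha\leq\cW_1$ along the flow. By \eqref{eq:Q} and continuity, $Y$ stays positive. Hence $\cW\geq\cW_0$ and $\cC\leq7$, and the flow remains in $\mathcal G$.

Suppose that no bubble forms for any small $\alpha$. We obtain critical metrics $\g_\alpha\in\mathcal G$ of unit volume. The trace of the Euler--Lagrange equation is $\Delta u=0$, so $u$ is a constant, bounded independently of $\alpha$. The equation then says that the Bach tensor is a bounded multiple of $\alpha uE$. In particular, $\Delta\Ric$ is quadratic in the curvature, with coefficients bounded as $\alpha\to0$. A curvature bound therefore gives bounds on all derivatives of the curvature, by elliptic regularity, and the lower bound on $Y$ prevents collapse. Let $\alpha\to0$, rescaling at points of maximal curvature if the curvature is unbounded. In every case, we conclude that \emph{either $\mathcal G$ contains a Bach-flat metric, or some sequence $\g_j\in\mathcal G$ converges to a bubble $X$.}

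\subsection{Compactifying the bubble}
The bubble $X$ has curvature in $L^2$ and satisfies the Euclidean-type Sobolev inequality. By Tian and Viaclovsky~\cite[Thm.~1.1]{TV1}, whose hypothesis on $b_1$ was removed in \cite{TV2}, such a bubble has finitely many ends, each asymptotic to a cone $\R^4/\Gamma$. By \cite[Thm.~1.2]{AV}, the ends are ALE of order $2$.

We claim that each $\Gamma$ is trivial. Annuli in the end are orientable, so their embeddings into $M$ lift to $\widetilde M$. Radial test functions on long annuli give $\limsup Y(\widetilde M,\g_j)^2\leq384\pi^2/|\Gamma|$. By \eqref{eq:Q}, $\inf_jY(\widetilde M,\g_j)^2>64\pi^2\chi(\widetilde M)$. Hence $|\Gamma|<6/\chi(\widetilde M)$. If $\Gamma$ were nontrivial, then $\R P^3$ would split the homotopy sphere $\widetilde M$ into two pieces $U,U'$, with $H_1(U)\oplus H_1(U')\cong\Z_2$. This is impossible, since these two groups have isomorphic torsion by Alexander duality.

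On each end there is a harmonic function $\phi=r^{-2}+O(r^{-3})$, with the corresponding bounds on derivatives. The metric $\phi^2\g_X$ is scalar-flat and Bach-flat. In inverted coordinates $z$, it differs from the Euclidean metric by a tensor whose $l$-th derivatives are $O(|z|^{1-l})$. Such a metric extends smoothly over $z=0$, after a change of coordinates, by \cite[Thm.~1.8]{AV}. Thus $X$ is conformal to the complement of $m\geq1$ points in a closed Bach-flat manifold $\widehat X$. Points have zero capacity, so $Y(\widehat X)>0$.

Small spheres around these points embed in $M$, and they separate it because $b_1(M)=0$. Therefore
\[
M\cong\widehat X\,\#\,M_1\,\#\cdots\#\,M_m.
\]
One summand has the same type as $M$, and the others are homotopy spheres. If instead $\mathcal G$ contains a Bach-flat metric, let $\widehat X$ denote $M$ with that metric.

\subsection{Identifying the summands}
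In types (S) and (R), the universal cover of $\widehat X$ is a homotopy sphere with $2\cW_+=\cW<\frac{32}3$. In type (C), every metric in $\mathcal G$ has $\cW_+=\frac12(\cW-12)<2$, so $\cW_+(\widehat X)\leq2$, while $(2\chi+3\sigma)(\widehat X)\geq3$. In all cases, the universal cover of $\widehat X$ has $\cW_+<\frac43(2\chi+3\sigma)$. By \eqref{eq:Q} and Proposition~\ref{prop:gap}, it has $W_+\equiv0$.

If its signature is zero, then also $W_-\equiv0$, and $\widehat X$ is conformal to the round $S^4$ or $\R P^4$ by Kuiper's theorem. Otherwise, we use Poon's theorem~\cite{Poon}: a closed simply-connected self-dual $4$-manifold with positive scalar curvature and signature $1$ is conformal to the Fubini--Study $\C P^2$. This finishes the proof if $\widehat X=M$.

If there is a bubble, the Gauss--Bonnet formula on $X$ gives
\[
7\geq\cC(X)=\tfrac12\cW(\widehat X)-4\chi(\widehat X)+8m.
\]
For $\widehat X=S^4$, $\C P^2$, and $\R P^4$, the right side is $8m-8$, $8m-6$, and $8m-4$, respectively. So $m=1$. Moreover, $\widehat X\neq S^4$, since $X$ is not flat. In particular, no bubble occurs in type (S), and in that case $M\cong S^4$.

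In types (C) and (R), we have $M\cong\widehat X\#M_1$ with $M_1$ a homotopy sphere. It remains to show that $M_1\cong S^4$. Fix a large $\ell$. Inverted and rescaled normal coordinates $\zeta$ at the added point of $\widehat X$ give, for large $j$, an annulus $\{1\leq|\zeta|\leq\ell\}\subset M$ on which some $\g'\in[\g_j]$ is as $C^2$-close to $|\mathrm d\zeta|^2$ as we wish. Replace the $\widehat X$ side by the flat ball $\{|\zeta|\leq1\}$, interpolating on $\{1\leq|\zeta|\leq2\}$. This yields a metric $\mathrm h$ on $M_1$, and increases $\cW$, as well as $\cW_+$ in type (C), by an arbitrarily small amount. Since $\cW(\mathrm h)=2\cW_+(\mathrm h)$, we get $\cW(\mathrm h)<\frac{32}3$ in both types.

To see that $Y(\mathrm h)>0$, take logarithmic cutoffs with $\psi_1^2+\psi_2^2=1$, where $\psi_1$ is supported in $\{|\zeta|<\ell\}$, $\psi_2$ vanishes on $\{|\zeta|\leq2\}$, and $\|\nabla\psi_i\|_4\to0$ as $\ell\to\infty$. The form $\mathcal E(\phi)=\int6|\nabla\phi|^2+12u\phi^2$ of $\mathrm h$ satisfies
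\[
\mathcal E(\phi)=\sum_i\Big(\mathcal E(\psi_i\phi)-6\int|\nabla\psi_i|^2\phi^2\Big)\geq(c_0-o(1))\|\phi\|_4^2.
\]
Here $c_0>0$ comes from the Euclidean Sobolev inequality for $\psi_1\phi$ and from the lower bound on $Y(\g_j)$ for $\psi_2\phi$. Hence $Y(\mathrm h)>0$, and $M_1\cong S^4$ by the case (S) already proved.

\subsection{The case of equality}\label{sec:equality}
Suppose $\cW(\g)=\frac{16}3\chi(M)$. If $\g$ is not Bach-flat, a small perturbation lowers $\cW$ and keeps $Y>0$, so the strict case applies. If $\g$ is Bach-flat, apply Proposition~\ref{prop:gap} to $\widetilde M$. The alternative $W_+\equiv0$ would give $b_+=0$ and $12b_-=\frac{16}3(2+b_-)$, which has no integer solution. So equality holds throughout \eqref{eq:chain}, and Proposition~\ref{prop:gap} applies with both orientations. As in \cite[Thm.~C]{CGZ}, the two resulting Einstein metrics are homothetic by Obata's theorem, and hence locally symmetric. A closed simply-connected symmetric Einstein $4$-manifold with $W_+\neq0$ and $W_-\neq0$ is a product of two round $2$-spheres of equal radii. This completes the proof of Theorem~\ref{thm:conf}.\qed

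\begin{thebibliography}{CGY03}
\bibitem[AV12]{AV} A. G. Ache and J. A. Viaclovsky, \emph{Obstruction-flat asymptotically locally Euclidean metrics}, Geom. Funct. Anal. 22 (2012); arXiv:1106.1249.
\bibitem[Bes87]{Besse} A. L. Besse, \emph{Einstein manifolds}, Springer, 1987.
\bibitem[BKM24]{BKM} R. G. Bettiol, M. Kummer, and R. A. E. Mendes, \emph{Geography of pinched four-manifolds}, Comm. Anal. Geom. 32 (2024), 1255--1310.
\bibitem[Bou10]{Bour} V. Bour, \emph{Fourth order curvature flows and geometric applications}, arXiv:1012.0342.
\bibitem[BH26]{BH} S. Brendle and P. K. Hung, \emph{A metric on $S^2\times S^2$ with positive sectional curvature}, arXiv:2608.19068.
\bibitem[BS08]{BS} S. Brendle and R. Schoen, \emph{Classification of manifolds with weakly $1/4$-pinched curvatures}, Acta Math. 200 (2008).
\bibitem[CGY02]{CGY1} S.-Y. A. Chang, M. J. Gursky, and P. C. Yang, \emph{An equation of Monge--Amp\`ere type in conformal geometry, and four-manifolds of positive Ricci curvature}, Ann. of Math. 155 (2002).
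\bibitem[CGY03]{CGY2} S.-Y. A. Chang, M. J. Gursky, and P. C. Yang, \emph{A conformally invariant sphere theorem in four dimensions}, Publ. Math. IH\'ES 98 (2003).
\bibitem[CGZ20]{CGZ} S.-Y. A. Chang, M. J. Gursky, and S. Zhang, \emph{A conformally invariant gap theorem characterizing $\mathbb{CP}^2$ via the Ricci flow}, Math. Z. 294 (2020); arXiv:1809.05918.
\bibitem[Che91]{Chen} H. Chen, \emph{Pointwise $\frac14$-pinched $4$-manifolds}, Ann. Global Anal. Geom. 9 (1991).
\bibitem[DR19]{DR} R. Di\'ogenes and E. Ribeiro Jr., \emph{Four-dimensional manifolds with pinched positive sectional curvature}, Geom. Dedicata 200 (2019).
\bibitem[GG24]{GG} A. R. Gover and M. J. Gursky, \emph{The anti-self-dual deformation complex and a conjecture of Singer}, J. Reine Angew. Math. (2024).
\bibitem[Gur98]{G1} M. J. Gursky, \emph{The Weyl functional, de Rham cohomology, and K\"ahler--Einstein metrics}, Ann. of Math. 148 (1998).
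\bibitem[Gur99]{G2} M. J. Gursky, \emph{The principal eigenvalue of a conformally invariant differential operator, with an application to semilinear elliptic PDE}, Comm. Math. Phys. 207 (1999).
\bibitem[Gur00]{G3} M. J. Gursky, \emph{Four-manifolds with $\delta W^+=0$ and Einstein constants of the sphere}, Math. Ann. 318 (2000).
\bibitem[Lai26]{Lai} M. Lai, \emph{Normalized Weyl energy and the differential topology of four-manifolds}, arXiv:2611.30761.
\bibitem[PT09]{PT} P. Petersen and T. Tao, \emph{Classification of almost quarter-pinched manifolds}, Proc. Amer. Math. Soc. 137 (2009).
\bibitem[Poo86]{Poon} Y. S. Poon, \emph{Compact self-dual manifolds with positive scalar curvature}, J. Differential Geom. 24 (1986).
\bibitem[TV05]{TV1} G. Tian and J. Viaclovsky, \emph{Bach-flat asymptotically locally Euclidean metrics}, Invent. Math. 160 (2005).
\bibitem[TV08]{TV2} G. Tian and J. Viaclovsky, \emph{Volume growth, curvature decay, and critical metrics}, Comment. Math. Helv. 83 (2008).
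\bibitem[Vil85]{V1} M. Ville, \emph{On $\frac14$-pinched $4$-dimensional Riemannian manifolds of negative curvature}, Ann. Global Anal. Geom. 3 (1985).
\bibitem[Vil89]{V2} M. Ville, \emph{Les vari\'et\'es riemanniennes de dimension $4$ $\frac4{19}$-pinc\'ees}, Ann. Inst. Fourier 39 (1989).
\end{thebibliography}
\end{document}
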